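\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\let\eps=\varepsilon
\let\phi=\varphi
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\OO{\mathcal O}
\def\MM{\mathcal M}
\def\KK{\mathcal K}
\def\XX{\mathcal X}
\def\z{\zeta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Continuation of maps into real analytic targets]
{Analytic continuation of holomorphic maps into real analytic targets
of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A holomorphic germ from a minimal real analytic hypersurface into a
compact strictly pseudoconvex real analytic hypersurface of any
dimension is shown to extend along a path if the target is
semialgebraic, if the germ is rigid, or if it extends along the path as
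a smooth CR map. Without such a condition the statement fails, even for
a nonspherical target in $\C^3$. We also prove that every smooth CR map
from a minimal real analytic generic manifold into a real analytic set
without complex curves is real analytic everywhere.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The subject of this paper is the continuation along paths of a
holomorphic germ $f$ which sends a real analytic hypersurface
$M\subset\C^n$ into a real analytic, not necessarily algebraic, target
$M'\subset\C^N$. We call a germ $f$ at $p\in M$ \emph{rigid} if at no
point $q\in M$ close to $p$ is there a sequence of holomorphic germs
$g_k$ with $g_k(M)\subset M'$ and $g_k(q)\ne f(q)$ whose Taylor
coefficients at $q$ converge to those of $f$. The main result is as
follows.

\begin{thm}\label{main}
Let $M$ be a connected real analytic minimal hypersurface in $\C^n$,
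$n>1$, and let $M'$ be a compact strictly pseudoconvex real analytic
hypersurface in $\C^N$. Let $f$ be a holomorphic germ at $p\in M$ with
$f(M)\subset M'$, and let $\gamma$ be any path on $M$ starting at $p$.
Then $f$ extends holomorphically along $\gamma$, sending $M$ to $M'$,
in each of the following cases:
\begin{enumerate}
\item[(a)] $M'$ is semialgebraic;
\item[(b)] $f$ is rigid;
\item[(c)] $f|_M$ extends along $\gamma$ as a $C^\infty$ CR map into $M'$.
\end{enumerate}
\end{thm}

Condition (c) is clearly also necessary. When $M'$ is a sphere,
continuation along paths is due to Pinchuk \cite{pi2} for strictly
pseudoconvex $M$; see Mir and Zaitsev \cite{mz} for minimal $M$. For
real algebraic $M'$ it is the main theorem of Shafikov and Verma
\cite{sv}, who also raised the problem of real analytic targets.
Ivashkovich \cite{iv}, using an example from \cite{im}, pointed out a
gap in the argument of \cite{sv}. For strictly pseudoconvex $M$ he
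recovered meromorphic continuation, proved that it is holomorphic when
$M'$ is locally spherical, and left the nonspherical case open. Case
(a), whose proof does not rely on \cite{sv}, settles that question.

For $n=N$, Pinchuk \cite{pi1} proved that a biholomorphic germ extends
along all paths if $M$ is strictly pseudoconvex and $M'$ is
nonspherical. Spherical targets are excluded by an example of Burns and
Shnider \cite{bs}. The case when $M$ has weakly pseudoconvex points is
listed as open in \cite{pss}. Case (b) gives a positive answer whenever
the germs of $M'$ at distinct points near $f(p)$ are inequivalent. In
general the answer is negative: in Section~4.4 we construct a minimal
$M\subset\C^3$, a compact strictly pseudoconvex nonspherical
$M'\subset\C^3$, and a biholomorphic germ which does not extend. So the
algebraicity in \cite{sv} can be neither dropped nor replaced by
nonsphericity.

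Case (c) comes from a regularity theorem which needs no compactness or
pseudoconvexity and holds in any codimension.

\begin{thm}\label{t2}
Let $M\subset\C^n$ be a real analytic generic submanifold which is
minimal at every point. Let $M'$ be a real analytic subset of an open
set in $\C^N$ which contains no germ of a complex curve. Then every
$C^\infty$ CR map $f:M\to M'$ extends holomorphically to a
neighbourhood of $M$.
\end{thm}

Compact real analytic sets contain no complex curves \cite{df}. Hence a
proper holomorphic map $D\to D'$ between bounded domains in $\C^n$ and
$\C^N$, $n>1$, with smooth real analytic boundaries extends past
$\overline D$ as soon as it is smooth on $\overline D$.

Analyticity on a \emph{dense open subset} of $M$ was obtained by
Forstneri\v c \cite{f} for strictly pseudoconvex hypersurfaces and by
Mir \cite{mir} for CR submanifolds; we use Mir's theorem to get
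started. Analyticity everywhere was known for algebraic targets
\cite{mmz}. For strictly pseudoconvex real analytic hypersurfaces it is
a long-standing conjecture, which Pinchuk and Sukhov \cite{ps} proved
for $N<2n$. Theorem~\ref{t2} proves it in all dimensions. The
analogous statement for formal maps is due to Lamel and Mir \cite{lm}.

Cases (a) and (b) are consequences of a local result on extension as a
correspondence.

\begin{thm}\label{corr}
Let $M\subset\C^n$, $n>1$, be a connected real analytic minimal
hypersurface. Let $M'$ be the zero set of a real analytic function on
an open set $W\subset\C^N$, and assume that it contains no germ of a
complex curve. Let $\gamma:[0,1]\to M$ be a path with $\gamma(1)=b$,
and let $f_s$, $0\le s<1$, be the continuation along $\gamma$ of a germ
$f$ with $f(M)\subset M'$. Suppose that $f_s(\gamma(s))$ has a cluster
value $b'\in M'$ as $s\to1$, and that either $M'$ is semialgebraic or
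$f$ is rigid.

Then there is a holomorphic correspondence $F$ on a neighbourhood $U_b$
of $b$, with $F(M\cap U_b)\subset M'$, whose graph contains the graph
of $f_s$ for all $s$ close to $1$. If near $b'$ the set $M'$ lies in a
strictly pseudoconvex real analytic hypersurface, then $F$ is a
holomorphic map.
\end{thm}

We do not know whether continuity, in place of smoothness, is enough in
Theorem~\ref{main}(c).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

We refer to \cite{ber} for CR geometry and to \cite{c} for complex
analytic sets. A holomorphic correspondence $U\to U'$ is given by an
analytic set in $U\times U'$ of pure dimension $\dim U$ whose
projection to $U$ is proper. For a holomorphic map $g$ we write
$g^*(x)=\overline{g(\overline x)}$, and $U^*$ is the conjugate of a
set~$U$.

Let $M=\{\rho(z,\overline z)=0\}$ be a real analytic generic
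submanifold of CR dimension $c$, with $0\in M$. In suitable coordinates
$z=({'z},{''z})\in\C^c\times\C^{n-c}$ its complexification near the
origin is
\[
\MM=\{\rho(z,\z)=0\}=\{{''z}=h({'z},\z)\}=\{{''\z}=h^*({'\z},z)\}.
\]
We take $\MM$ connected and invariant under
$(z,\z)\mapsto(\overline\z,\overline z)$, and use $(z,{'\z})$ as
coordinates on it. The Segre variety of $w$ is
$Q_w=\{z:\rho(z,\overline w)=0\}$.

For $t=(t_1,\dots,t_{2m})\in(\C^c)^{2m}$ the \emph{Segre chain} from
$x_0=p$ is defined by
\[
x_i=(t_i,h^*(t_i,x_{i-1}))\quad (i\text{ odd}),\qquad
x_i=(t_i,h(t_i,x_{i-1}))\quad (i\text{ even}).
\]
Two consecutive vertices, with the even one written first, form a point
of $\MM$ which we call a \emph{link}. Each link is a submersion from
the $(p,t)$-space to $\MM$. Put $v(p,t)=x_{2m}$. For $p\in M$ let
$t(p)$ be the value of $t$ for which all links equal $(p,\overline p)$,
and let
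\[
\Pi=\{t:\ t_{m+i}=t_{m-i}\text{ for }0<i<m,\ \ t_{2m}=0\}.
\]
If $t\in t(p)+\Pi$, the second half of the chain retraces the first, so
\begin{equation}\label{closed}
v(p,t)=p\quad\text{for } t\in t(p)+\Pi .
\end{equation}
Suppose that $M$ is minimal at $0$. By the criterion of Baouendi,
Ebenfelt and Rothschild (\cite{ber2}; see also
\cite[Theorem~2.1]{mz}), there is an $m$ such that $v(0,\cdot)$ has
rank $n$ at a generic point of $\Pi$ near $0$. We fix this $m$, a small
polydisc $P$ about $t=0$, and a small ball $U_0$ about $0\in\C^n$. Then
all chains with $(p,t)\in U_0\times P$ are defined, and for
$p\in M\cap U_0$ we have $t(p)\in P$ and $v(p,\cdot)$ has rank $n$ at a
generic point of $(t(p)+\Pi)\cap P$.

From subanalytic geometry \cite{bm,dm} we use curve selection, local
conic structure, and Gabrielov's finiteness theorem: the fibres of a
bounded subanalytic set under a linear projection have a uniformly
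bounded number of connected components.

We need two elementary lemmas. The first holds in both the real and the
complex analytic category.

\begin{lem}\label{rank}
Let $u=g(x)$, $u=(u_1,\dots,u_\nu)$, be an analytic map on a connected
manifold. Let $\mathcal A$ be a ring of analytic functions of $(x,u)$
on a neighbourhood of its graph, stable under $\partial_u$, and let
$I\subset\mathcal A$ be the ideal of those vanishing on the graph. Let
$r$ be the maximal rank on the graph of $\{\partial_u\Theta:\Theta\in
I\}$. Renumber the $u_k$ and choose $\Theta_1,\dots,\Theta_r\in I$ so
that $\Delta=\det(\partial\Theta_i/\partial u_k)_{i,k\le r}\notin I$.
Then the vector fields
\[
V_l\Theta=\det\frac{\partial(\Theta_1,\dots,\Theta_r,\Theta)}
{\partial(u_1,\dots,u_r,u_l)},\qquad r<l\le\nu,
\]
preserve $I$. Near any point of the graph where $\Delta\ne0$, all
elements of $I$ vanish on the manifold $\{\Theta_1=\dots=\Theta_r=0\}$.
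\end{lem}

\begin{proof}
The inclusion $V_lI\subset I$ expresses the maximality of $r$. For
fixed $x$ the $V_l$ form a frame of the tangent bundle of the manifold
in question. So the restriction of $\Theta\in I$ to this manifold
vanishes to infinite order at $g(x)$.
\end{proof}

Call a function \emph{$q$-valent} if it is constant or takes each value
at no more than $q$ points.

\begin{lem}\label{valent}
Let $g_j$ be $q$-valent holomorphic functions on a fixed disc or
annulus centred at $0$. If each Laurent coefficient of $g_j$ is bounded
in $j$, then the sequence $g_j$ is locally bounded.
\end{lem}

\begin{proof}
A sequence of $q$-valent functions which is bounded on a circle is
locally bounded. Indeed, along a subsequence the points where the
nonconstant ones equal $0$ or $1$ accumulate on a finite set. Off this
set Montel's theorem applies, and near it the maximum principle does.
If now the maximum $m_j$ of $|g_j|$ on a circle centred at $0$ tended
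to infinity, a limit of $g_j/m_j$ would be a nonzero function all of
whose Laurent coefficients vanish.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{corr}}

The plan is the following. In Sections 3.1 and 3.2 we show that the
values of $f$ along a Segre chain solve a system of equations from a
finite-dimensional family, defined on a domain of fixed size. This part
allows any codimension and is used again for Theorem~\ref{t2}. In
Section~3.3 we show that, for a hypersurface $M$, an $n$-dimensional
analytic extension of the graph has its fibre over $b$ inside $M'$.
This excludes points of indeterminacy. In Sections 3.4 and 3.5 we
construct such an extension under each of the two hypotheses.

\subsection{Reflection identities}
Let $M$ be generic and minimal at $0$, and let $\Omega\subset M\cap
U_0$ be connected and open. Let $f$ be holomorphic near $\Omega$ with
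values in a domain $U'\subset\C^N$. Let $\rho'(u,\omega)$ be
holomorphic on $U'\times U'^*$ and real for $\omega=\overline u$.
Assume that $\rho'(f,\overline f)=0$ on $\Omega$, and that
\begin{equation}\label{nocurve}
\begin{gathered}
\{\rho'(u,\overline u)=0\}\text{ contains no complex curve through }f(p)\\
\text{for all $p$ in some nonempty open subset of }\Omega .
\end{gathered}
\end{equation}
Let $\mathcal R=\OO(\MM\times U'\times U'^*)$. In the \emph{polynomial
case}, when $U'=\C^N$ and $\rho'$ is a polynomial, we take instead
$\mathcal R=\OO(\MM)[u,\omega]$.

Let $\XX\subset\MM$ be a small connected neighbourhood of
$\{(p,\overline p):p\in\Omega\}$, invariant under
$(z,\z)\mapsto(\overline\z,\overline z)$. For a function $\phi$ on
$\XX$ put $\phi^*(z,\z)=\overline{\phi(\overline\z,\overline z)}$. A
meromorphic function on $\XX$ will be called a \emph{function of $z$}
if it is locally independent of ${'\z}$. Suppose that $\KK$ is a set of
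functions of $z$ which contains the components of $f$ and is stable
under $\partial_z$. Denote by $\mathcal R[\KK^*]$ the ring of functions
of $(z,\z,u)\in\XX\times U'$ generated by the $\phi^*$, $\phi\in\KK$,
and the $a(z,\z,u,f^*(\z))$, $a\in\mathcal R$. By the chain rule it is
stable under $\partial_u$ and under holomorphic vector fields on $\MM$.
We write $\Theta|_f$ for the result of substituting $u=f(z)$.

The next lemma rests on a double reflection, as in \cite{sv,ps}. The
way we carry it out follows the deformation method of Mir and Lamel
\cite{mir,lm}.

\begin{lem}\label{refl}
There is such a set $\KK$, with all its elements holomorphic off one
proper analytic subset of $\XX$, for which
$\mathcal B=\mathcal R[\KK^*]$ has the following properties.
\begin{enumerate}
\item[(i)] There is $\Theta\in\mathcal B^N$ with $\Theta|_f\equiv0$ and
$\det\partial_u\Theta|_f\not\equiv0$.
\item[(ii)] Each $\phi\in\KK$ equals $A_\phi|_f/B_\phi|_f$ for some
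$A_\phi,B_\phi\in\mathcal B$ with $B_\phi|_f\not\equiv0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal A$ be the ring obtained from the set of all derivatives
of $f$. Apply Lemma~\ref{rank} to $\mathcal A$ and the graph $u=f(z)$,
and split $u=(u^1,u^2)\in\C^r\times\C^{N-r}$. Near a point of the graph
where $\Delta\ne0$ the zero set of $I$ has the form
$u^1=\psi(z,\z,u^2)$. The derivatives in ${'\z}$ preserve $I$, so
$\psi$ is independent of ${'\z}$. Put
\[
\Phi(z,\sigma)=\bigl(\psi(z,f^2(z)+\sigma),\,f^2(z)+\sigma\bigr)
=\sum_\beta\phi_\beta(z)\sigma^\beta,\qquad\sigma\in\C^{N-r}.
\]
Then $\beta!\,\phi_\beta=((\Delta^{-1}V)^\beta u)|_f$. Thus the
components of the $\phi_\beta$ are functions of $z$ on all of $\XX$,
with poles in $\{\Delta|_f=0\}$, and $\phi_0=f$. Let $\KK$ consist of
these components and all their derivatives. Then
$\mathcal B\supset\mathcal A$.

Apply Lemma~\ref{rank} to $\mathcal B$, over the complement in $\XX$ of
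the zeros of $\Delta|_f$ and $(\Delta|_f)^*$. Denote the resulting
ideal and rank by $I'$ and $r'$. A proper analytic subset of $\XX$
contains no open piece of $\{(p,\overline p):p\in\Omega\}$. So we can
choose $p$ as in \eqref{nocurve} such that both minors are nonzero over
$(p,\overline p)$. The zero set of $I'$ over $(p,\overline p)$ is then,
near $f(p)$, a complex manifold $Y$ of dimension $N-r'$. Since
$I\subset I'$, it lies in the image of $\Phi(p,\cdot)$.

We have $\rho'(u,f^*(\z))\in I$, hence
$\rho'(\Phi(z,\sigma),f^*(\z))=0$ near $(p,\overline p,0)$. By
conjugation $\rho'(f(z),\Phi^*(\z,\sigma))=0$. The Taylor coefficients
in $\sigma$ of $\rho'(u,\Phi^*(\z,\sigma))$ belong to $\mathcal B$, and
therefore to $I'$. It follows that
$\rho'(u,\overline{\Phi(p,\sigma)})=0$ for $u\in Y$ and small $\sigma$.
In particular $\rho'(u,\overline u)=0$ on $Y$. By \eqref{nocurve} we
get $r'=N$, which is (i).

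Let $\mathbb F$ be the field of fractions of $\mathcal B|_f$, and let
$L$ be a holomorphic vector field on $\MM$. By (i),
$Lf=-((\partial_u\Theta)^{-1}L\Theta)|_f$ has components in $\mathbb
F$. Hence $\mathbb F$ is stable under $L$. It contains the components
of the $\phi_\beta$, so it contains $\KK$.
\end{proof}

\subsection{Extension along Segre chains}
For $p\in\Omega$ consider the germ at $t(p)$ of the map
\[
F_p(t)=\bigl(f^*(x_1),f(x_2),\dots,f^*(x_{2m-1}),f(x_{2m})\bigr)
\in (U'^*\times U')^m .
\]
Its last block is $f\circ v(p,\cdot)$. Iteration of reflection
identities along chains goes back to \cite{ber2}; for sphere and Nash
targets see \cite{mz,lmr}. For an analytic target the intermediate
values cannot be eliminated algebraically, so we keep them as unknowns.

\begin{prop}\label{chain}
There are finitely many holomorphic maps $E_\beta(p,u_0,t,u)$ from
$U_0\times U'\times P\times(U'^*\times U')^m$ to $\C^{2mN}$ with the
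following property. For each $p$ in a dense subset of $\Omega$, some
linear combination $E(t,u)=\sum\lambda_\beta E_\beta(p,f(p),t,u)$
satisfies, near $t(p)$,
\[
E(t,F_p(t))\equiv0,\qquad
\det\partial_uE(t,F_p(t))\not\equiv0\ \text{ on }\ t(p)+\Pi .
\]
In the polynomial case the $E_\beta$ are polynomials in $u$.
\end{prop}

\begin{proof}
Write $\Theta$, $A_\phi$, $B_\phi$ as polynomials in elements of
$\KK^*$ with coefficients in $\mathcal R$. Put $\KK_{2m}=\varnothing$.
Going down in $i$, let $\KK_{i-1}$ be the finite set of elements of
$\KK$ whose conjugates occur in $\Theta$, or in $A_\phi$, $B_\phi$ for
some $\phi\in\KK_i$.

Regard the values of $f$ or $f^*$ at $x_0,\dots,x_{2m}$ as independent
variables $u_0,\dots,u_{2m}$, and the values of $\KK_0$ at $x_0$ as
independent variables $\Lambda$. On the $i$th link we use
Lemma~\ref{refl} if $i$ is even, and its conjugate if $i$ is odd. By
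(ii) and induction, the values at $x_i$ of $\KK_i$ (of $\KK_i^*$ for
odd $i$) are expressed as quotients of holomorphic functions of
$(p,t,u_0,\dots,u_i,\Lambda)$ which are polynomial in $\Lambda$.
Substitute the expressions at $x_{i-1}$ into equation (i) on the $i$th
link and clear denominators. This gives $N$ equations in
$(p,t,u_0,\dots,u_i,\Lambda)$. Let $E$ be the system of all these
equations for $i=1,\dots,2m$, and let $E_\beta$ be its coefficients as
a polynomial in~$\Lambda$.

Let $\mathcal N\subset\XX$ be a proper analytic set which contains the
poles of $\KK$, the zeros of $\det\partial_u\Theta|_f$ and of the
finitely many $B_\phi|_f$ used, and the conjugates of these sets.
Suppose that $(p,\overline p)\notin\mathcal N$, and give $u_0$ and
$\Lambda$ their actual values at $p$. Consider a chain with $t$ near
$t(p)$ and no link in $\mathcal N$. At $(t,F_p(t))$ all denominators
are nonzero and $E=0$. The matrix $\partial_uE$ is block triangular,
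and its diagonal blocks are nonzero multiples of $\partial_u\Theta|_f$
or of its conjugate. So it is invertible.

The links are submersions and $M$ is generic. Hence, for $p$ in a dense
subset of $\Omega$, the first $m$ links avoid $\mathcal N$ for generic
$(t_1,\dots,t_m)$. The corresponding chain with $t\in t(p)+\Pi$ has no
other links.
\end{proof}

\subsection{The fibre over $b$}
For the rest of Section~3 we are in the setting of Theorem~\ref{corr},
and $\rho$, $\rho'$ are defining functions of $M$ near $b$ and of $M'$
near $b'$.

\begin{lem}\label{fibre}
Let $Z$ be a connected normal complex space of dimension $n$, and let
$\pi:(Z,x_0)\to(\C^n,b)$ and $\pi':(Z,x_0)\to(\C^N,b')$ be holomorphic,
with $\pi$ of generic rank $n$. Suppose that there are points $x_j\to
x_0$ such that $\pi(x_j)\in M$ and $\pi'=g_j\circ\pi$ near $x_j$, where
$g_j$ is a holomorphic germ sending $M$ to $M'$. Then:
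\begin{enumerate}
\item[(i)] $\pi'$ is constant on $\pi^{-1}(b)$ near $x_0$.
\item[(ii)] If $x_0$ is isolated in $\pi^{-1}(b)$, then for $x,y$ near
$x_0$
\begin{equation}\label{inv}
\rho\bigl(\pi(x),\overline{\pi(y)}\bigr)=0\ \Longrightarrow\
\rho'\bigl(\pi'(x),\overline{\pi'(y)}\bigr)=0 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Shrink $Z$, and let $Z^*$ be $Z$ with the conjugate structure. The two
functions in \eqref{inv}, call them $R$ and $R'$, are holomorphic on
$Z\times Z^*$. Let $H$ be the union of the irreducible components of
$\{R=0\}$ on which $R'$ vanishes. Near $(x_j,x_j)$ the implication
\eqref{inv} holds, by the invariance of Segre varieties under $g_j$. So
$(x_0,x_0)\in H$. The set $H$ has pure dimension $2n-1$ and is
symmetric under $(x,y)\mapsto(y,x)$.

(i) The fibre $H_x=\{y:(x,y)\in H\}$ lies in $\pi^{-1}(Q_{\pi(x)})$,
so it has pure dimension $n-1$ if it is nonempty. Since $Z$ is locally
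irreducible, the projection $H\to Z$ is open by Remmert's open mapping
theorem. For $x\in\pi^{-1}(b)$ the fibre $H_x$ is a union of
irreducible components of the \emph{fixed} set $D=\pi^{-1}(Q_b)$.

Let $D^0$ be the union of the finitely many components of $H_{x_0}$
through $x_0$. On each of them choose a point which lies on no other
component of $D$. Openness at these points gives
\begin{equation}\label{D0}
D^0\subset H_x\quad\text{for all }x\in\pi^{-1}(b)\text{ near }x_0 .
\end{equation}
For such $x$ we get $x_0\in H_x$. By symmetry $x\in H_{x_0}$, so that
$x\in D^0$. Now \eqref{D0} gives $x\in H_x$, that is, $\pi'(x)\in M'$.
Thus $\pi'$ maps the germ of $\pi^{-1}(b)$ into $M'$. As $M'$ contains
no complex curves, (i) follows.

(ii) Suppose that the germ of $\{R=0\}$ at $(x_0,x_0)$ has components
not contained in $H$, and let $H'$ be their union. Grothendieck's
connectedness theorem \cite[Exp.~XIII, 2.1]{g} says that if the
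components of the zero set of one function on an irreducible germ of
dimension $k$ are divided into two nonempty groups, then the two unions
meet in dimension at least $k-2$. Hence $\dim H\cap H'\ge2n-2$.

Let $B\subset Z$ be the proper analytic set where $\pi$ is not locally
biholomorphic. If $x\notin B$, then near $(x,y)$ the set $\{R=0\}$ is a
graph over an open subset of $\C^{n-1}\times Z^*$, so it is locally
irreducible. The same holds if $y\notin B$. Therefore $H\cap H'\subset
B\times B^*$, and $H\cap H'$ contains a product $C_1\times C_2^*$ of
$(n-1)$-dimensional germs at $x_0$. Since $\pi$ is finite, $\pi(C_1)$
and $\pi(C_2)$ are germs of complex hypersurfaces at $b$, and
$\rho(z,\overline w)=0$ for $z\in\pi(C_1)$, $w\in\pi(C_2)$. Taking
$w=b$, and then $z=b$, we see that both germs equal $Q_b$. So
$Q_b\subset M$ near $b$, contrary to minimality.
\end{proof}

\subsection{Rigid maps}
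We use the Cartan--Kuranishi prolongation theorem \cite{k}, together
with the Cartan--K\"ahler theorem, in the following form. Let $A_k$,
$k\ge0$, be germs at points $a_k$ of real analytic submanifolds of the
spaces of $k$-jets of maps $M\to W$. Assume that the natural
projections $A_0\to M$ and $(A_{k+1},a_{k+1})\to(A_k,a_k)$ are
submersions, and that $A_{k+1}$ lies in the first prolongation of
$A_k$. Then for all large $k$ the system $A_k$ is involutive, and each
point of $A_k$ near $a_k$ is the $k$-jet of a real analytic solution
of~$A_k$.

\begin{lem}\label{rigid}
If $f$ is rigid, there is a real analytic map $G:M\times W\to\R^{2N}$
which vanishes on the graph of $f|_M$, and whose Jacobian $J_G$ with
respect to $(\Re u,\Im u)$ does not vanish identically on this graph.
\end{lem}

\begin{proof}
Let $\mathcal J^k$ be the manifold of $k$-jets, at points of $M$, of
holomorphic maps into $W$. It is the product of $M\times W$ and a
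Euclidean space. Since $M$ is generic, it is a submanifold of the space
of $k$-jets of maps $M\to W$. Let $S_k$ be the ring of real polynomials
on the Euclidean factor with coefficients in $C^\omega(M\times W)$, and
let $I_k\subset S_k$ be the ideal of functions vanishing on the $k$-jets
of $f$. By Lemma~\ref{rank}, for generic $q\in M$ near $\gamma(0)$ the
zero set of $I_k$ is, near $a_k=j^k_qf$, a manifold $A_k$ submersing
onto $M$. Total derivatives along real analytic vector fields on $M$
send $I_k$ into $I_{k+1}$. So $A_{k+1}$ lies in the prolongation
of~$A_k$.

The fields $V_l$ of Lemma~\ref{rank} span the tangent spaces to the
fibres of $A_k\to M$, and they act as derivations of the integral
domain $S_k/I_k$. In characteristic zero each of them extends to a
derivation $\delta$ of the field of fractions of $S_{k+1}/I_{k+1}$. If
$y_i$ are the new jet coordinates, then
$V_l+\sum\delta(y_i)\partial/\partial y_i$ annihilates $I_{k+1}$ at
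$a_{k+1}$, provided that no denominator vanishes there. Hence
$A_{k+1}\to A_k$ is a submersion for generic $q$. By Baire's theorem
one point $q$ serves for all $k$.

Suppose that the fibres of $A_0\to M$ have positive dimension. Then for
each large $k$ there are solutions $g_k$ of $A_k$ with $g_k(q)\ne f(q)$
and $j^k_qg_k$ arbitrarily close to $a_k$. They are real analytic CR
maps, so they extend holomorphically. They take values in $M'$, because
the defining function of $M'$ lies in $I_0$. This contradicts rigidity.
Thus the rank in Lemma~\ref{rank} equals $2N$ for $S_0$, as required.
\end{proof}

\subsection{Extension as a correspondence}
Take $b=0$, and choose $s_j\to1$ with $f_{s_j}(\gamma(s_j))\to b'$. In
both cases we construct $Z$, $\pi$, $\pi'$ as in Lemma~\ref{fibre} such
that
\begin{equation}\label{goal}
\begin{gathered}
x_0\text{ is isolated in }\pi^{-1}(b),\text{ and }A=(\pi,\pi')(Z)\\
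\text{contains the graph of }f_{s_j}\text{ for infinitely many }j .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Semialgebraic target.}
Fix $t^*\in\Pi\cap P$ at which $v(0,\cdot)$ has rank $n$, and a linear
map $\ell$ such that $(v(0,\cdot),\ell)$ is locally biholomorphic at
$t^*$. There are balls $U_1\subset U_0$ and $S$ about the origins such
that, for every $p\in M\cap U_1$, the map
\begin{equation}\label{coord}
t\mapsto\bigl(v(p,t),\,\ell(t-t(p)-t^*)\bigr)
\end{equation}
sends a neighbourhood of $t(p)+t^*$ in $P$ biholomorphically onto
$U_1\times S$. Choose $s$ with $\gamma([s,1])\subset U_1$, write $f$
for $f_s$, and let $\Omega\subset M\cap U_1$ be a small connected
neighbourhood of $\gamma(s)$.

Let $X$ be the real Zariski closure of $f(\Omega)$. The points of
$X\cap M'$ which are limits of points of $X\setminus M'$ form a
semialgebraic set of dimension less than $\dim X$. The set $f(\Omega)$
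is not contained in its Zariski closure. So $X\subset M'$ near $f(p)$
for $p$ in a nonempty open subset of $\Omega$, and a polynomial
defining $X$ satisfies \eqref{nocurve}.

Apply the polynomial case of Proposition~\ref{chain} at a suitable
$p\in\Omega$. By the Jacobian criterion, the components of $F_p$ are
algebraic over the field of fractions of $\OO(P)$. So each component
$f^\nu$ of $f$ satisfies
\[
\textstyle\sum_k a_k(t)\,f^\nu(v(p,t))^k=0
\]
near $t(p)$, with $a_k\in\OO(P)$ not all zero. By \eqref{closed} this
identity persists near the convex set $(t(p)+\Pi)\cap P$. Write it in
the coordinates \eqref{coord}, and give the second coordinate a generic
small value. We obtain a nonzero polynomial $T_\nu$ over $\OO(U_1)$
with $T_\nu(z,f^\nu(z))=0$. These identities persist along
$\gamma|_{[s,1)}$.

Consider the common zeros of the $T_\nu(z,u_\nu)$ at which no leading
coefficient vanishes. Their closure in $U_1\times\C^N$ is analytic of
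pure dimension $n$. One irreducible component of its germ at $(b,b')$
contains the graph of $f_{s_j}$ for infinitely many $j$. Let $Z$ be the
normalization of this component, with the two coordinate projections.
The map $(\pi,\pi')$ is finite, so Lemma~\ref{fibre}(i) gives
\eqref{goal}.

\medskip\noindent\emph{Rigid map.}
By the identity theorem, the conclusion of Lemma~\ref{rigid} holds for
all $f_s$ with the same $G$. In a small ball about $(b,b')$ consider
the semianalytic set
\[
T=\{(q,u)\in M\times W:\ G=0,\ J_G\ne0,\ q\notin Q_b\}.
\]
By local conic structure, $T$ has finitely many components, and each of
them meets every smaller concentric ball in a connected set. Some
component $T_0$ contains open pieces of the graph of $f_{s_j}|_M$,
arbitrarily close to its base point, for infinitely many $j$. Locally
$T_0$ is the graph of a real analytic map on $M$. By connectedness all
these maps are CR and take values in $M'$.

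Curve selection gives a real analytic arc $(c(\tau),c'(\tau))$ which
equals $(b,b')$ at $\tau=0$ and lies in $T_0$ for $\tau>0$. Complexify
$G$ and $\tau$, and consider near $(0,b,b')$ the analytic set
\[
Y=\{(\tau,z,u):\ \rho(z,c^*(\tau))=0,\ \
G(z,c^*(\tau),u,c'^*(\tau))=0\}.
\]
Let $\tau_0>0$ be small, and let $g$ be the holomorphic germ defined by
$T_0$ at the corresponding point of the arc. Since $J_G\ne0$ there,
near $(\tau_0,c(\tau_0),c'(\tau_0))$ the set $Y$ is the $n$-dimensional
manifold $\{\rho(z,c^*(\tau))=0,\ u=g(z)\}$. Let $Z$ be the
normalization of an irreducible component of the germ $Y$ which
contains these manifolds for a sequence $\tau_0\to0$. Put $\pi=z$ and
$\pi'=u$.

Since $c(\tau)\notin Q_b$, we have $\rho(b,c^*(\tau))\not\equiv0$. So
the hypersurface $\{\rho(z,c^*(\tau))=0\}$ projects finitely onto the
$z$-space. Hence $\pi$ has generic rank $n$, and $\tau=0$ on
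$\pi^{-1}(b)$. By Lemma~\ref{fibre}(i), $x_0$ is isolated in
$\pi^{-1}(b)$. Therefore $A$ is an analytic set near $(b,b')$. It
contains open pieces of $T_0$ arbitrarily close to $(b,b')$, hence all
of $T_0$ in a small ball. This proves \eqref{goal}.

\medskip\noindent\emph{End of the proof.}
By \eqref{goal}, $A$ has pure dimension $n$, and there are small
neighbourhoods $U_b$ and $U'_{b'}$ such that $A$ does not meet
$\overline{U_b}\times\partial U'_{b'}$. So $A$ defines a holomorphic
correspondence $F:U_b\to U'_{b'}$. For a large $j$ as in \eqref{goal},
the graphs of $f_s$, $s\ge s_j$, remain in $A$ by the identity theorem,
since they cannot reach $U_b\times\partial U'_{b'}$. Taking $x=y$ in
\eqref{inv} gives $F(M\cap U_b)\subset M'$.

Suppose finally that $M'$ lies near $b'$ in a strictly pseudoconvex
real analytic hypersurface. Apply Lemma~\ref{fibre} to this
hypersurface, with $\rho'$ strictly plurisubharmonic. If $z\in M$ is
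near $b$ and $u,w\in F(z)$, then by \eqref{inv} all four terms of
\[
\rho'(u,\overline u)-\rho'(u,\overline w)-\rho'(w,\overline u)
+\rho'(w,\overline w)
\]
vanish. This expression equals the complex Hessian of $\rho'$ at $b'$
evaluated on $u-w$, up to $o(|u-w|^2)$ as $u,w\to b'$. So $u=w$. Thus
$F$ is single valued over $M$. Since $M$ is not contained in the branch
locus, $F$ has only one sheet and is a holomorphic map.
Theorem~\ref{corr} is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of other results}

\subsection{Proof of Theorem~\ref{main}}
In cases (a) and (b), let $s_0$ be the supremum of those $s$ for which
$f$ extends along $\gamma|_{[0,s]}$. The hypersurface $M'$ is the zero
set of the squared distance function in a tubular neighbourhood. By
compactness, $f_s(\gamma(s))$ has a cluster value in $M'$ as $s\to
s_0$. Theorem~\ref{corr} extends $f$ holomorphically to a neighbourhood
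of $\gamma(s_0)$, so $f$ extends along the whole path. In case (c),
apply Theorem~\ref{t2} to each of the smooth CR maps which make up the
extension.

\subsection{Extension along rays}
The equations of Proposition~\ref{chain} can be used only while the
values stay in the domain of $\rho'$, and their Jacobian may degenerate
as $p$ moves. The following lemma shows that bounds on the derivatives
at one point nevertheless propagate to a fixed distance along a
suitable ray.

\begin{lem}\label{ray}
Let $E(t,u,\lambda)$, $u\in\C^\nu$, be a holomorphic map with values in
$\C^\nu$, defined near $(t^0,u^0,\lambda^0)$, and let
$J=\det\partial_uE$. Let $F_j$ be holomorphic germs at points $t^j$
such that $(t^j,F_j(t^j),\lambda^j)\to(t^0,u^0,\lambda^0)$,
\[
E(t,F_j(t),\lambda^j)\equiv0,\qquad
\sup_j|\partial^\alpha F_j(t^j)|<\infty\ \text{ for every }\alpha .
\]
Let $e_j\to e$ be vectors such that $J(t,F_j(t),\lambda^j)\not\equiv0$
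on the line $t^j+\C e_j$. Then, after passing to a subsequence, there
are $\delta>0$ and an angle $\theta$ in any prescribed open interval
such that:
\begin{enumerate}
\item[(i)] $F_j$ extends along the segment $t^j+\sigma e^{i\theta}e_j$,
$0\le\sigma\le\delta$, as a solution of $E=0$, with $J\ne0$ for
$\sigma>0$. Each $\partial^\alpha F_j$ is bounded on these segments
uniformly in $j$.
\item[(ii)] The maps $\sigma\mapsto F_j(t^j+\sigma e^{i\theta}e_j)$
converge in $C^\infty[0,\delta]$ to a map which, for small $\sigma$, is
the sum of a convergent power series in $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D$ be the unit disc, $D(a,r)$ the disc with centre $a$ and radius
$r$, and $B$ the unit ball of $\C^\nu$. After rescaling we may assume
that $u^0=0$, and that $E(t+se',u,\lambda)$ is holomorphic near
$(s,u)\in\overline D\times\overline B$ for $(t,e',\lambda)$ in a closed
polydisc containing all $(t^j,e_j,\lambda^j)$. Let $C_j\subset D\times
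B$ be the irreducible component of $\{E(t^j+se_j,u,\lambda^j)=0\}$
which contains the graph of $s\mapsto F_j(t^j+se_j)$. It is a curve,
and $C_j^0=C_j\cap\{J\ne0\}$ is unramified over $D$.

At each point of $C_j^0$ the implicit function theorem gives a germ
$u=F(t)$ solving $E=0$. Its derivatives $\partial^\alpha F$ define
holomorphic functions $h_\alpha$ on $C_j^0$. Each $h_\alpha$ is the
quotient of a fixed holomorphic function of $(t,u,\lambda)$ by a power
of $J$. Gabrielov's theorem gives constants $q$ and $q_\alpha$,
independent of $j$, such that $C_j\setminus C_j^0$ has at most $q$
points, $s$ is $q$-valent on $C_j^0$, and the components of $h_\alpha$
are $q_\alpha$-valent. In particular the areas of the $C_j$ are
bounded.

For a Borel set $S\subset D$, let $\mu_j(S)$ be the area, counted with
multiplicity, of the projection to $B$ of $C_j\cap(S\times B)$, plus
the number of points of $C_j\setminus C^0_j$ over $S$. These measures
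have total mass at most some constant $K$.

\medskip\noindent\emph{Step 1. There is $\kappa\in(0,1)$ with the
following property. If $D(a,r)\subset D$, $\mu_j(D(a,r))<1/2$, and
$(a,u)\in C_j$ with $|u|\le1/2$, then the branch of $C_j$ through
$(a,u)$ is a holomorphic graph over $D(a,\kappa r)$.}

Otherwise take a sequence of counterexamples with $\kappa\to0$, and
rescale $D(a,r)$ to $D$. By the valency bounds the rescaled curves have
bounded area. By Bishop's theorem a subsequence converges to an
analytic curve $C\subset D\times B$, and as currents to a positive
holomorphic chain supported on $C$. The marked points tend to some
$(0,u)\in C$ with $|u|\le1/2$. A component of $C$ through this point
and contained in $\{0\}\times B$ would have area at least $\pi/4>1/2$
by Lelong's inequality. This is excluded by the bound on $\mu_j$. So
$(0,u)$ is isolated in $C\cap\{s=0\}$. Hence, in a fixed product
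neighbourhood of $(0,u)$, the curves eventually project properly onto a
disc. These coverings are unramified because $\mu_j<1$, so they split
into graphs. This is a contradiction.

\medskip\noindent\emph{Step 2. Choice of the ray.}
Choose more than $2K$ directions $\theta$ in the given interval, and
$\eta\in(0,1/2)$ so small that the sectors $\bigcup_{\sigma>0}D(\sigma
e^{i\theta},\eta\sigma)$ are disjoint. Along a subsequence, one fixed
sector has $\mu_j<1/2$. This determines $\theta$. Call a point $a$
\emph{light} if $0<|a|\le1/2$ and $\mu_j(D(a,\eta|a|))<1/2$. All points
$\sigma e^{i\theta}$, $0<\sigma\le1/2$, are light.

Call an interval $[2^{-k-1},2^{-k}]$, $k\ge1$, \emph{heavy} if the
annulus $2^{-k-2}<|s|<2^{-k+1}$ has $\mu_j\ge1/2$. There are at most
$6K$ heavy intervals. If $|a|$ lies in one of the remaining intervals,
then $a$ is light.

We say that a sequence of subsets of $C^0_j$ is \emph{controlled} if
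each $h_\alpha$ is bounded on them uniformly in $j$. Note that the
$s$-derivatives of the $h_\alpha$, including $du/ds$, are then bounded
too. Choose $\eps_j>0$ tending to $0$ so fast that the initial germs
are defined and controlled over $(0,\eps_j]e^{i\theta}$. Cut
$[\eps_j,1/2]$ into a bounded number of consecutive intervals
$[r_j,R_j]$ of two kinds: \emph{short} ones, with $R_j\le2r_j$, and
\emph{long} ones, for which all points of $r_j\le|s|\le R_j$ are light.
Along a subsequence, the number and the kinds of the intervals are
constant and their endpoints converge. We pass through the intervals in
order. The inductive assumption is that $r_j\to0$, that the
continuation along the ray up to $r_je^{i\theta}$ is controlled, and
hence that $u\to0$ on it.

\medskip\noindent\emph{Step 3. Short intervals.}
Let $(a_j,u_j)$ be a controlled sequence with $a_j$ light and
$|u_j|\le1/2$. By Step~1 the branch through it is defined over
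$D(a_j,\kappa\eta|a_j|)$. In the variable $(s-a_j)/(\kappa\eta|a_j|)$,
every Taylor coefficient of $h_\alpha$ is bounded. By
Lemma~\ref{valent} the branches over the discs of half the radius are
controlled. If $a_j\to0$ and $u_j\to0$, then $u\to0$ on these branches,
and the argument can be repeated any bounded number of times. This
carries the inductive assumption across a short interval.

\medskip\noindent\emph{Step 4. Long intervals.}
By Step~3 we may continue the branch $q$ times around the circle
$|s|=r_j$, with control and with $u\to0$. It first closes up after
$l\le q$ turns, and we may assume that $l$ is independent of $j$. Let
$r'_j$ be the supremum of those $r\in[r_j,R_j]$ for which the branch
extends, with $|u|<1/2$, to the $l$-sheeted cover of $r_j\le|s|\le r$.
By Step~1 it extends to the $l$-sheeted cover of
\[
(1-\kappa\eta)r_j<|s|<(1+\kappa\eta)r'_j .
\]
By the minimality of $l$ this cover is embedded in $C_j^0$. So the
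components of $h_\alpha=\sum_{k\in\mathbb Z}c_ks^{k/l}$ are
$q_\alpha$-valent on it.

For $k<0$, Cauchy's inequality on $|s|=r_j$ bounds $|c_k|r_j^{k/l}$,
and hence $|c_k|(r_j')^{k/l}$. For $k\ge0$, apply the same inequality
to the $s$-derivative of $h_\alpha$ of order $d=\lceil k/l\rceil$. It
bounds $|c_k|r_j^{k/l-d}$, and hence $|c_k|$. Thus every Laurent
coefficient of $h_\alpha$ in the variable $(s/r_j')^{1/l}$ is bounded
in $j$. Lemma~\ref{valent} gives control over $|s|=r'_j$, and the
maximum principle gives control over $r_j\le|s|\le r_j'$.

In particular $|u|\le o(1)+\mathrm{const}\cdot r_j'$ there. If
$r'_j<R_j$, then $|u|$ attains the value $1/2$ over $|s|=r'_j$. So for
large $j$ we have $r'_j\ge\min(R_j,\delta_0)$, with $\delta_0>0$
independent of $j$. If $R_j\to0$, we have reached the next interval.
Otherwise (i) is proved. The second case must eventually occur, since
the last interval ends at $1/2$.

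\medskip
For (ii), the Arzel\`a--Ascoli theorem gives a $C^\infty$ limit
$w(\sigma)$. By Bishop's theorem the points $(\sigma
e^{i\theta},w(\sigma))$ lie on an analytic curve in $D\times B$. So for
small $\sigma>0$ the map $w$ is the sum of a convergent Puiseux series.
Since $w$ is smooth at $0$, no fractional exponents occur.
\end{proof}

\subsection{Proof of Theorem~\ref{t2}}
We work near an arbitrary point of $M$, taken to be $0$. Choose a
neighbourhood $U'$ of $f(0)$ and $\rho'\in\OO(U'\times U'^*)$ defining
$M'$ in $U'$. Shrink $U_0$ so that $M\cap U_0$ is connected and is
mapped into~$U'$.

By Mir's theorem \cite{mir}, a $C^\infty$ CR map from a minimal real
analytic CR submanifold into a real analytic CR submanifold without
complex curves is real analytic on a dense open set. The set $M'$ is a
countable union of real analytic CR submanifolds, and by Baire's
theorem some open subset of $M\cap U_0$ is mapped into one of them. So
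the open set of points of $M\cap U_0$ near which $f$ extends
holomorphically is nonempty. Let $\Omega$ be one of its components. It
suffices to show that $f$ extends holomorphically near any point
$b\in\overline\Omega\cap M\cap U_0$, for then $\Omega=M\cap U_0$.

Take points $p_j\to b$ from the dense set in Proposition~\ref{chain}.
Since $M$ is generic, each holomorphic derivative $\partial^\alpha f$
on $\Omega$ is obtained by applying to $f|_M$ a differential operator
with smooth coefficients on $M\cap U_0$. So these derivatives have
limits at $b$, which define a formal power series $\hat f$ centred at
$b$. In particular, every derivative of $F_j=F_{p_j}$ at $t(p_j)$ is
bounded. We normalize the coefficients $\lambda_\beta$ to be bounded,
and regard $(p_j,f(p_j),(\lambda_\beta))$ as the parameter $\lambda^j$
of Lemma~\ref{ray}. We may assume that it converges.

First we move along closed chains. Choose $e\in\Pi$ such that
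$v(b,\cdot)$ has rank $n$ at $t(b)+se$ for all small $s\ne0$. By
Proposition~\ref{chain} there are $e_j\in\Pi$, $e_j\to e$, with
$J\not\equiv0$ on $t(p_j)+\C e_j$. Lemma~\ref{ray}(i) continues $F_j$
to points
\[
t^j=t(p_j)+s_0e_j\ \longrightarrow\ t^*=t(b)+s_0e,
\]
where $s_0\ne0$ is small and fixed. At $t^j$ all derivatives of $F_j$
are bounded, $J\ne0$, and the values of $F_j$ stay in a compact subset
of $(U'^*\times U')^m$. By \eqref{closed} the endpoint of the chain has
remained at $p_j$. So the last block of $F_j$ near $t^j$ is still
$f\circ v(p_j,\cdot)$, with the original germ of $f$ at $p_j$.

Next we move the endpoint. By Tumanov's theorem \cite{t}, $f$ extends
holomorphically, and continuously up to $M$, to a wedge
\[
\mathcal W=\{z\text{ near }b:\ \rho(z,\overline z)\in\Gamma\},
\]
where $\Gamma\subset\R^{n-c}$ is an open convex cone. By boundary
uniqueness this extension agrees with the germ of $f$ at $p_j$. Let
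$\mathcal C$ be the set of vectors $e'$ for which
$d\rho_b(\partial_tv(b,t^*)e')\in\Gamma$. It is a nonempty open cone,
because $v(b,\cdot)$ has rank $n$ at $t^*$.

Fix $e'\in\mathcal C$. There is a sector
$\Sigma=\{0<|s|<\delta',\ |\arg s|<\delta'\}$ such that, for
$s\in\Sigma$ and large $j$, the points $v(p_j,t^j+se')$ and
$v(b,t^*+se')$ lie in $\mathcal W$. Apply Lemma~\ref{ray} again, at the
points $t^j$, in the direction $e'$, with $|\theta|<\delta'$. Along the
resulting ray, within $\Sigma$, the last block of $F_j$ equals $f\circ
v(p_j,\cdot)$. Its limit is therefore $f(v(b,t^*+\sigma
e^{i\theta}e'))$. The Taylor series of this limit at $\sigma=0$ is the
restriction to the ray of the formal series $\hat g=\hat f\circ
v(b,\cdot)$ centred at $t^*$. By Lemma~\ref{ray}(ii), $\hat g$
converges on the line $t^*+\C e'$ near $t^*$, and its sum equals
$f\circ v(b,\cdot)$ on an initial part of the ray. By the identity
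theorem,
\begin{equation}\label{agree}
\hat g(t^*+se')=f(v(b,t^*+se'))\quad\text{for all small }s\in\Sigma .
\end{equation}

Let $\hat g_k$ be the homogeneous part of $\hat g$ of degree $k\ge1$.
We have shown that $\sup_k|\hat g_k(e')|^{1/k}<\infty$ for each
$e'\in\mathcal C$. By Baire's theorem the bound is uniform on some
ball, and then on the unit ball by Cauchy's inequalities. So $\hat g$
converges. Composing it with a local section of $v(b,\cdot)$, we see
that $\hat f$ converges.

Take a small truncated open subcone of $t^*+\mathcal C$ which
$v(b,\cdot)$ maps into $\mathcal W$ and into the domain of $\hat f$. By
\eqref{agree} and the identity theorem on each ray, $(f-\hat f)\circ
v(b,\cdot)$ vanishes on this subcone. Thus $f=\hat f$ on an open subset
of $\mathcal W$ with $b$ in its closure. Hence $f=\hat f$ on $\mathcal
W$ near $b$, and by continuity on $M$ near $b$. Theorem~\ref{t2} is
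proved.

\subsection{A nonspherical counterexample}
We perturb the construction of Burns and Shnider \cite{bs} and blow up
the source. For small $\eps>0$, let $M$ be a neighbourhood of the
origin in the hypersurface
\[
\Im w=|z_1|^2+\bigl(|w|^2+\eps(\Im w)^2\bigr)|z_2|^2
\]
of $\C^3$. It is smooth, and it is minimal because its Levi form does
not vanish. Put
\[
M'=\bigl\{u\in\C^3:\ |u_1|^2+(1+\eps\sin^2\vartheta)|u_2|^2
=\sin\vartheta,\ \ \vartheta=-\log|u_3|\in[0,\pi]\bigr\}.
\]
This is a compact connected smooth real analytic hypersurface. With
$0\le\arg w\le\pi$, the map
\[
f(z_1,z_2,w)=\bigl(z_1w^{-1/2},\ z_2w^{1/2},\ e^{i\log w}\bigr)
\]
is locally biholomorphic near $M\setminus\{w=0\}$ and sends this set
into $M'$. It has no limit as $w\to0$ along the segment $\{z=0,\
w>0\}\subset M$. So it does not extend along this segment to the
origin.

In the local coordinates $(z_1,wz_2,w)$, renamed $(z_1,z_2,x+iy)$, the
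hypersurface $M'$ has the equation
\[
y=|z|^2+\eps\,\frac{y^2}{x^2+y^2}\,|z_2|^2 .
\]
For $\eps=0$ it is spherical. By compactness, $M'$ is strictly
pseudoconvex for small $\eps$. Near a point with $z=0$ and $x>0$ the
equation becomes
\[
y=|z|^2+\eps x^{-2}|z|^4|z_2|^2+O(|z|^{10}),
\]
where the right side depends only on $|z_1|^2$, $|z_2|^2$ and $x$. To
reach the Chern--Moser normal form \cite{cm} it only remains to
reparametrize the chain $z=0$ by a map
$(z,w)\mapsto(\sqrt{g'(w)}\,z,g(w))$. Such a map multiplies the term of
type $(3,3)$ by a positive factor and adds to it a multiple of $|z|^6$.
So this term cannot be removed, and $M'$ is nonspherical.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
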